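\documentclass[11pt,reqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbf{T}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\mfG}{\mathfrak{G}}
\newcommand{\mfO}{\mathfrak{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mrd}{\mathrm{d}}
\newcommand{\YM}{\mathrm{YM}}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}
\newcommand{\scal}[1]{\langle #1\rangle}
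\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ad}{Ad}

\title{Global existence and ergodicity for the 2D Yang--Mills\\ Langevin dynamic in the DeTurck gauge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the renormalised stochastic Yang--Mills heat flow with DeTurck--Zwanziger term on the two-dimensional torus almost surely exists for all time, for every compact structure group and every initial condition. This answers a question of Chandra, Chevyrev, Hairer and Shen. Non-explosion was previously known only for the process on gauge orbits, which is built by repeatedly restarting the equation in a better gauge.

For semisimple groups we show moreover that, at any positive time, the solutions started from all points of a gauge orbit form a tight family. They converge in total variation to a unique invariant measure on connections, which is a gauge-fixed version of the Yang--Mills measure.

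The motion along the orbits is a randomly forced harmonic map heat flow, which is energy critical. Our main tools are a Liouville theorem showing that all its bubbles are unstable, and lower bounds on the energy dissipated when the noise excites these instabilities.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The subject of this paper is the long-time behaviour of the Langevin dynamic for the Yang--Mills (YM) measure on the torus $\T^2$. Let $G$ be a connected compact Lie group and fix an $\Ad$-invariant scalar product on its Lie algebra $\mfg$. A connection on the trivial bundle $\T^2\times G$ is a $\mfg$-valued $1$-form $A$, on which maps $g\colon\T^2\to G$ act by
\[
A^g\eqdef gAg^{-1}-(\mrd g)g^{-1}\;.
\]
The formal density $\exp(-\int|F_A|^2)$ of the YM measure is constant on the orbits of this action, so the Langevin equation $\partial_tA=-\mrd_A^*F_A+\xi$ is degenerate. Adding the term $-\mrd_A\mrd^*A$ of DeTurck \cite{DeT83} and Zwanziger \cite{Zwa81}, which is tangent to the orbits, gives the parabolic stochastic Yang--Mills (SYM) equation
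\begin{equation}\label{eq:SYM}
\partial_tA_i=\Delta A_i+\xi_i+\big[A_j,2\partial_jA_i-\partial_iA_j+[A_j,A_i]\big]\;,\qquad i=1,2\;.
\end{equation}
Here $\xi_1,\xi_2$ are independent $\mfg$-valued space-time white noises, and repeated indices $j$ are summed.

Chandra, Chevyrev, Hairer and Shen \cite{CCHS22} constructed local solutions to \eqref{eq:SYM} and found a renormalisation which makes them gauge covariant in law. By changing the gauge whenever the solution becomes unnecessarily large, they obtained a Markov process on the space of orbits. They left open whether this process can explode, and they asked the stronger question of whether solutions to \eqref{eq:SYM} itself are global \cite[Sec.~1.3]{CCHS22}. The first question has since been settled \cite{CS26,BCHZ26}. We settle the second.

The two questions are of a different nature. If the noise is switched off and $A=0^g$ is a pure gauge, then \eqref{eq:SYM} reduces to the harmonic map heat flow for $g\colon\T^2\to G$. For maps from a disc into $S^2$, this flow can blow up in finite time by concentrating a harmonic sphere, or ``bubble'' \cite{CDY92}, and $S^2$ has a totally geodesic immersion into every non-abelian $G$. Along such a solution $A$ explodes while its orbit does not move, so no gauge invariant estimate can detect the singularity. Furthermore, since \eqref{eq:SYM} is subcritical, the noise becomes weaker at the scale of a shrinking bubble.

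\subsection{Outline of results}

Our first result is that solutions to \eqref{eq:SYM} almost surely never explode. The second is that, if $\mfg$ is semisimple, the equation finds a good gauge by itself: its solution at any time $t>0$ is tight, uniformly over all initial conditions in an orbit, although orbits are unbounded. From this we deduce that \eqref{eq:SYM} has a unique invariant probability measure, which attracts every solution and projects to the YM measure. Precise statements are in Section~\ref{sec:main}.

For the proof we write $A=B^g$, where $B$ solves \eqref{eq:SYM} from a good representative of the initial orbit and $g$ solves a harmonic map heat flow forced by $B$. Let $N=\|\nabla g\|_\infty$ and let $E$ be the Dirichlet energy of $g$. At scale $1/N$, either $g$ is dissipating energy or it is close to a harmonic map from the plane into $G$, and we show that all such non-constant maps are linearly unstable. The noise has relative size $1/N$ at this scale, so it takes $\log N$ natural time units to have an effect. We prove that within this time $g$ moves by an amount of order one with probability bounded below, which costs energy of order $1/\log N$. The sum of $1/\log N$ over dyadic $N$ diverges, so a finite amount of energy cannot pay for a singularity.

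This is not yet enough, because the rough forcing can inject energy at a rate $N^{\eps}E$, and one bubble cannot compensate for this when $E$ is close to $N^2$. In that regime we show that the linearised flow has almost $N^2$ unstable modes, which the noise excites simultaneously. The two estimates together make $E+c\log\log N$ a Lyapunov function with superlinear decay.

\subsection{Relation to previous work}

Chevyrev and Shen \cite{CS26} proved that the YM measure is the unique invariant measure of the process on orbits, and that this process does not explode. Bringmann, Cao, Hairer and Zhao \cite{BCHZ26} recently obtained global existence, uniform bounds and a unique invariant measure for the Yang--Mills--Higgs flow, with pure YM as a special case. These results all hold modulo gauge transformations, and we use those of \cite{CS26} as an input. The global problem for \eqref{eq:SYM} is also discussed by Bringmann and Cao \cite[Sec.~1.2.1]{BC23}. The proposal to use the stationary law of \eqref{eq:SYM} as a gauge fixing is due to Zwanziger \cite{Zwa81}. We are not aware of an earlier proof that this law exists in the continuum for a non-abelian group.

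Noise does not prevent bubbling in general: Hocquet \cite{Hoc19} showed that a symmetry-preserving noise produces blow-up for maps into $S^2$. What helps us is the geometry of the target. The instability of harmonic spheres in compact Lie groups is classical \cite{BRS87}, and the test function we use is suggested by the loop of flat connections attached to a harmonic map \cite{Uhl89}. We need a version without a bound on the energy. For this we adapt the argument by which the Gribov region is shown to be bounded \cite{DZ89}, in a form reminiscent of the Jacobian estimates of \cite{CLMS93}.

Comparing two nearby trajectories in order to show that few of them stay near a saddle point is an idea from optimisation \cite{JGNKJ17}, and following the Rayleigh quotient of their difference is familiar from backward uniqueness \cite{BT73}. In \cite{BCHZ26} the noise is likewise used to push the dynamic away from critical points, there of the YM action.

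\subsection{Open problems}

Our method gives neither a rate of convergence to the invariant measure nor moment bounds for it. We only treat the gauge covariant renormalisation of \eqref{eq:SYM}; for any other choice there is no process on orbits to start from. Our analysis of $g$ uses only the Markov property of $B$ and the decomposition \eqref{eq:decomp} below. We therefore expect that it can be combined with \cite{BCHZ26} to include a Higgs field, but we do not carry this out.

\subsection{Outline of the paper}

Section~\ref{sec:main} contains the main results, the facts we quote, and the key estimate on $g$, Theorem~\ref{thm:gauge}. In Section~\ref{sec:instability} we prove the instability of harmonic maps, and in Section~\ref{sec:short} we collect deterministic short-time estimates. Section~\ref{sec:dissipation} contains the two dissipation estimates and the proof of Theorem~\ref{thm:gauge}. The main results are deduced in Section~\ref{sec:global}.

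\subsection{Notation and conventions}

We fix $\theta=10^{-3}$ and $\kappa=10^{-6}$. For $L\ge1$ let $\T_L=(\R/L\mathbf{Z})^2$, so that $\T^2=\T_1$. We write $\|\cdot\|$ and $\scal{\cdot,\cdot}$ for the $L^2$ norm and scalar product with respect to unnormalised Lebesgue measure, and $\CC^s$, $H^s$ for the H\"older and Sobolev spaces, with $\|f\|_{\CC^{-\kappa}}=\sup_{t\le1}t^{\kappa/2}\|e^{t\Delta}f\|_\infty$. We use freely the smoothing estimates for the heat flow and the standard product bounds
\begin{equation}\label{eq:products}
\begin{gathered}
\|fb\|_{\CC^{-\kappa}}\lesssim\|f\|_{\CC^{1/2}}\|b\|_{\CC^{-\kappa}}\;,\qquad
\|fb\|_{H^{-1/4}}\lesssim\|f\|_{H^{1/4}}\|b\|_{\CC^{-\kappa}}\;,\\
\|fh\|_{H^{\pm1/4}}\lesssim\|f\|_{\CC^{1/2}}\|h\|_{H^{\pm1/4}}\;,
\end{gathered}
\end{equation}
all of which are uniform in $L$. Implicit constants, as well as $c,C>0$, never depend on $L$.

In Sections~\ref{sec:instability}--\ref{sec:dissipation}, $\mfg$ is semisimple and $G$ is its adjoint group. Then $G$ consists of orthogonal matrices and $\mfg$ of antisymmetric ones. Matrices are measured in the Hilbert--Schmidt norm, which on $\mfg$ is equivalent to the norm defining the noise. For a $G$-valued map $g$ we write
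\[
u_j\eqdef g^{-1}\partial_jg\;,\qquad E(g)\eqdef\tfrac12\|\nabla g\|^2=\tfrac12\|u\|^2\;,
\]
and $u',\tilde u,\bar u$ are obtained in the same way from $g',\tilde g,\bar g$. Note that $|u|=|\nabla g|$ and that $u$ is \emph{flat}, meaning that $\partial_1u_2-\partial_2u_1+[u_1,u_2]=0$.

\section{Main results}\label{sec:main}

\subsection{Global existence and invariant measure for the SYM equation}

For $\alpha\in(\frac23,1)$, let $(\Omega^1_\alpha,|\cdot|_\alpha)$ be the separable Banach space of connections from \cite[Thm.~2.1]{CCHS22}. Smooth forms are dense in it, and $\CC^\gamma\subset\Omega^1_\alpha\subset\CC^{\alpha-1}$ continuously for $\gamma>\alpha/2$. The closure $\mfG^{0,\alpha}$ of the smooth gauge transformations in $\CC^\alpha(\T^2,G)$ acts continuously on $\Omega^1_\alpha$, and the action is bounded on bounded sets \cite[Thm.~3.27]{CCHS22}. The orbit space $\mfO_\alpha$ is Polish, and
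\[
\rho(a)\eqdef\inf_{g\in\mfG^{0,\alpha}}|a^g|_\alpha
\]
is a continuous gauge invariant function \cite[Sec.~7.4]{CCHS22}.

By the \emph{solution to SYM} started from $a\in\Omega^1_\alpha$ we mean the maximal solution $A$ of \cite[Thm.~2.4]{CCHS22} with the gauge covariant renormalisation of \cite[Thm.~2.9]{CCHS22}. We denote by $T^*$ its blow-up time and by $P_t(a,\cdot)$ the law of $A(t)$.

\begin{theorem}[Global existence]\label{thm:global}
For every connected compact Lie group $G$, every $\alpha\in(\frac23,1)$ and every $a\in\Omega^1_\alpha$, one has $T^*=\infty$ almost surely.
\end{theorem}

\begin{theorem}[Uniformity along orbits]\label{thm:tight}
Let $\mfg$ be semisimple and $\alpha\in[1-\kappa,1)$. For all $t,M>0$, the family $\{P_t(a,\cdot):\rho(a)\le M\}$ is tight on $\Omega^1_\alpha$.
\end{theorem}

\begin{theorem}[Ergodicity]\label{thm:ergodic}
Let $\alpha\in[1-\kappa,1)$. SYM has an invariant probability measure on $\Omega^1_\alpha$ if and only if $\mfg$ is semisimple. In this case the invariant measure $\nu$ is unique, its image in $\mfO_\alpha$ is the YM measure $\mu_\YM$, and for every $M>0$
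\[
\lim_{t\to\infty}\ \sup_{\rho(a)\le M}\|P_t(a,\cdot)-\nu\|_{\mathrm{TV}}=0\;.
\]
\end{theorem}

\begin{remark}
Solutions enter every $\Omega^1_{\alpha'}$ with $\alpha'<1$ immediately. Hence uniqueness of $\nu$, and convergence to it from each fixed initial condition, hold for all $\alpha\in(\frac23,1)$.
\end{remark}

We rely on the following known facts.

\begin{enumerate}[label=(K\arabic*)]
\item\label{K:local} \emph{Local theory} \cite[Thms.~2.4, 4.13, Rem.~2.7]{CCHS22}. The solution is a strong Markov process, is a non-anticipative function of the noise, and is continuous in probability as a function of $a$. For $0<t<T^*$ it lies in $\Omega^1_{\alpha'}$ for all $\alpha'<1$. Write
\begin{equation}\label{eq:decomp}
A(t)=e^{t\Delta}a+\Psi(t)+R(t)\;,
\end{equation}
where $(\partial_t-\Delta)\Psi=\xi$ and $\Psi(0)=0$. Then $\Psi$ is continuous with values in $\Omega^1_\alpha$. For all $M>0$ and $\gamma\in(0,2\alpha-1)$ one has, with parabolic H\"older norms,
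\begin{equation}\label{eq:remainder}
\lim_{t\downarrow0}\ \inf_{|a|_\alpha\le M}\P\big[T^*>t\,,\ \|R\|_{\CC^\gamma([0,t]\times\T^2)}\le1\big]=1\;.
\end{equation}
The last statement is contained in the proof of \cite[Thm.~2.4]{CCHS22}. There the existence time and the norm of the fixed point are controlled by $|a|_\alpha$ and by the norm of a model which does not depend on $a$. The nonlinearity reconstructs to a distribution of regularity $2\alpha-3$, so that $R$ is bounded in $\CC^{2\alpha-1}$, and $R(0)=0$.

\item\label{K:cov} \emph{Gauge covariance} \cite[Thm.~2.9 and Sec.~7.3]{CCHS22}. Let $G$ be an adjoint group, let $B$ solve SYM, and let $g$ solve the \emph{gauge equation}
\begin{equation}\label{eq:gauge}
g^{-1}\partial_tg=\dv u+[B_j,u_j]
\end{equation}
with smooth initial condition. Then $(B,g)$ can be coupled with a solution $A$ to SYM in such a way that $A=B^g$ until $(B,g)$ blows up in $\Omega^1_\alpha\times\mfG^{0,\alpha}$.

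\item\label{K:orbit} \emph{The process on orbits.} If a solution to SYM almost surely satisfies $\lim_{t\uparrow T^*}\rho(A(t))=\infty$ on $\{T^*<\infty\}$, then its projection to $\mfO_\alpha$ is the Markov process of \cite[Def.~2.11, Thm.~2.13]{CCHS22}. From every initial condition this process is almost surely global, and the YM measure $\mu_\YM$ of the trivial bundle is its unique invariant probability measure \cite[Thm.~2.16 and its corollaries]{CS26}.

\item\label{K:feller} SYM is strong Feller; see \cite{HM18} and the proof of \cite[Prop.~10.1]{CS26}.
\end{enumerate}

\subsection{The gauge equation}

Equation \eqref{eq:gauge} is classically well-posed for short times, see Lemma~\ref{lem:step}. The three theorems above are consequences of the next one, whose bound does not depend on $g(0)$.

\begin{theorem}\label{thm:gauge}
Let $G$ be a semisimple adjoint group, $\alpha\in[1-\kappa,1)$ and $M\ge1$. There exist $K_*$ and $C$ with the following property. Let $B$ solve SYM with $|B(0)|_\alpha<M$, let $g$ solve \eqref{eq:gauge} with any $g(0)\in\CC^1(\T^2,G)$, and set
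\[
\sigma\eqdef\inf\{t:|B(t)|_\alpha\ge M\}\;,\qquad\tau_K\eqdef\inf\{t:\|\nabla g(t)\|_\infty\le K\}\;.
\]
\begin{enumerate}[label=(\roman*)]
\item\label{pt:nonexp} Almost surely, $\|\nabla g\|_\infty$ is bounded on $[0,\sigma\wedge t]$ for every $t<\infty$.
\item\label{pt:down} For every $K\ge K_*$ one has $\E[\tau_K\wedge\sigma]\le CK^{-\theta/2}$.
\end{enumerate}
\end{theorem}

The proof is given at the end of Section~\ref{sec:dissipation}.

\section{Instability of harmonic maps}\label{sec:instability}

The aim of this section is to show that the energy has a direction of descent wherever $g$ is nearly harmonic but far from constant. For a $\mfg$-valued $1$-form $u$ and a $\mfg$-valued function $\phi$, set
\[
Q_u(\phi)\eqdef\int|\nabla\phi|^2+\scal{u_j,[\phi,\partial_j\phi]}\;,\qquad
H_u\phi\eqdef-\Delta\phi-[u_j,\partial_j\phi]-\tfrac12[\dv u,\phi]\;.
\]
The operator $H_u$ is symmetric, also on matrix-valued functions, and has quadratic form $Q_u$. A map $g$ is harmonic when $\dv u=0$, in which case $Q_u$ is the second variation of its energy. We write $U(x,r)$ for the ball of radius $r$ around $x$ and $U_r=U(0,r)$.

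\begin{proposition}\label{prop:unstable}
There exist $R_0\ge1$ and $\eps_0,\mu_0\in(0,1)$ with the following property. Let $u$ be smooth and flat on the closure of $U=U(x,R_0r)$, with $|u(x)|\ge1/r$ and $|\dv u|\le\eps_0r^{-2}$ on $U$. Then there is a non-zero $\phi\in\CC^\infty_c(U,\mfg)$ such that $Q_u(\phi)\le-\mu_0r^{-2}\|\phi\|^2$.
\end{proposition}

The proof rests on the following Liouville theorem, in which no growth condition is imposed.

\begin{lemma}\label{lem:liouville}
Let $u$ be smooth, flat and divergence-free on $\R^2$. If $Q_u(\phi)\ge0$ for all $\phi\in\CC_c^\infty(\R^2,\mfg)$, then $u=0$.
\end{lemma}

\begin{proof}
Write $u=(-\partial_2\psi,\partial_1\psi)$. Flatness reads $\Delta\psi=-[\partial_1\psi,\partial_2\psi]$, so that $[u_j,\partial_j\psi]=-2\Delta\psi$. For a scalar cutoff $\chi$ we therefore have
\begin{align*}
0\le Q_u(\chi\psi)&=\int|\nabla(\chi\psi)|^2+2\chi^2\scal{\psi,\Delta\psi}\\
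&=\int-\chi^2|\nabla\psi|^2-2\chi\,\partial_j\chi\,\scal{\psi,\partial_j\psi}+|\nabla\chi|^2|\psi|^2\;.
\end{align*}
Since $\psi$ is only defined up to a constant, it follows that
\begin{equation}\label{eq:caccioppoli}
\int\chi^2|\nabla\psi|^2\le6\inf_{z\in\mfg}\int|\nabla\chi|^2|\psi-z|^2\;.
\end{equation}

Next take $\phi=spX\pm s^{-1}qY$ with scalar test functions $p,q$, unit vectors $X,Y\in\mfg$ and $s>0$. Then $[\phi,\partial_j\phi]=\pm(p\,\partial_jq-q\,\partial_jp)[X,Y]$. Using $\dv u=0$ and optimising over $s$, we obtain
\[
\Big|\int\scal{u_j,[X,Y]}\,p\,\partial_jq\Big|\lesssim\|\nabla p\|\,\|\nabla q\|\;.
\]
Let $p$ be supported in $U_1$ and let $q$ be a fixed test function which equals $x_1$, respectively $x_2$, on $U_1$. Since brackets span $\mfg$, this shows that $\|\nabla\psi\|_{H^{-1}(U_1)}\le C$ with $C$ depending only on $\mfg$. By Ne\v cas' inequality \cite{Nec66}, $\inf_z\|\psi-z\|_{L^2(U_1)}\lesssim\|\nabla\psi\|_{H^{-1}(U_1)}\le C$.

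The hypotheses are invariant under $\psi\mapsto\psi(r\,\cdot)$, so $\inf_z\|\psi-z\|_{L^2(U_r)}\lesssim r$ for all $r$. Now \eqref{eq:caccioppoli} gives $\nabla\psi\in L^2(\R^2)$. Applying \eqref{eq:caccioppoli} once more, together with Poincar\'e's inequality on an annulus, we get
\[
\int_{U_r}|\nabla\psi|^2\lesssim\int_{U_{2r}\setminus U_r}|\nabla\psi|^2\longrightarrow0\qquad\text{as }r\to\infty\;.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:unstable}]
By scaling we take $x=0$ and $r=1$. Suppose that, for every $n \ge 2$, $u^n$ is a counterexample with $R_0=n$ and $\eps_0=\mu_0=1/n$. Let $y_n$ maximise $(n-|y|)|u^n(y)|$ over $|y|\le n$ and set $r_n=1/|u^n(y_n)|$. Then $n-|y_n|\ge nr_n$, so $r_n\le1$ and $|u^n|\le2/r_n$ on $U(y_n,nr_n/2)$.

The forms $\hat u^n=r_nu^n(y_n+r_n\,\cdot)$ are flat on $U_{n/2}$ and satisfy there
\[
|\hat u^n|\le2\;,\qquad|\hat u^n(0)|=1\;,\qquad|\dv\hat u^n|\le1/n\;,\qquad Q_{\hat u^n}(\phi)\ge-\|\phi\|^2/n\;.
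\]
As their curl and divergence are bounded, they are bounded in $W^{1,p}_{\mathrm{loc}}$ for all $p<\infty$. A subsequence thus converges locally uniformly to a flat, divergence-free form $u$ on $\R^2$, which is smooth by elliptic regularity. It satisfies $|u(0)|=1$ and $Q_u\ge0$, contradicting Lemma~\ref{lem:liouville}.
\end{proof}

The next observation will guarantee that the noise acts on every unstable mode.

\begin{lemma}\label{lem:modes}
Let $u$ be a form on $\T_L$ with $\|u\|_{\CC^k}\lesssim_k1$ for all $k$. The negative eigenvalues of $H_u$ are $O(1)$, and $\|\phi\|_{H^k}\lesssim_k\|\phi\|$ for all $\phi$ in the span of the corresponding eigenfunctions. If $\phi$ is $\mfg$-valued with $H_u\phi=-\mu\phi$ and $\|\phi\|=1$, then
\begin{equation}\label{eq:overlap}
\scal{[\partial_j\phi,u_j],\phi}\le-\mu\;.
\end{equation}
\end{lemma}

\begin{proof}
We have $H_u\ge-C\|u\|_\infty^2$. Hence $\|H_u^k\phi\|\lesssim_k\|\phi\|$ on that span, and elliptic regularity applies. The left-hand side of \eqref{eq:overlap} equals $Q_u(\phi)-\|\nabla\phi\|^2$.
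\end{proof}

\section{The gauge equation on short time intervals}\label{sec:short}

In this section we compare solutions to the gauge equation with the unforced harmonic map heat flow, and use this comparison to measure the dissipation of energy.

\subsection{Deterministic estimates}

We consider on $\T_L$ the equation $g^{-1}\partial_tg=\dv u+[b_j,u_j]$, where $b$ is bounded in time with values in $\CC^{-\kappa}$. Equivalently,
\begin{equation}\label{eq:ambient}
\partial_tg=\Delta g+g\,\partial_jg^\top\partial_jg+g[b_j,g^\top\partial_jg]\;.
\end{equation}
We work with mild solutions for which $\|\nabla g\|_\infty+t^{1/4}\|\nabla g\|_{\CC^{1/2}}$ is locally bounded. Mollifying $b$ shows that they take values in $G$ and justifies the computations below.

If $g^{-1}\partial_tg=\dv u+f$ and $g'^{-1}\partial_tg'=\dv u'+f'$, then $w=g^{-1}g'-1$ satisfies $\partial_jw=(1+w)u_j'-u_j(1+w)$. Differentiating again, we obtain the exact identities
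\begin{align}
\partial_tw&=\Delta w+u_j\partial_jw-\partial_jw\,u_j'+(1+w)f'-f(1+w)\;,\label{eq:w}\\
u_j'-u_j&=(1+w)^\top\big(\partial_jw+[u_j,w]\big)\;.\label{eq:udiff}
\end{align}

\begin{lemma}\label{lem:energy}
Let $g,\bar g$ be $G$-valued maps of class $\CC^1$ and $\CC^2$ respectively. Then
\[
\big|E(g)-E(\bar g)-\tfrac12\|\nabla(g-\bar g)\|^2\big|\le\|\dv\bar u\|\,\|g-\bar g\|+\|\bar u\|_\infty^2\|g-\bar g\|^2\;.
\]
\end{lemma}

\begin{proof}
With $w=\bar g^{-1}g-1$, the expression on the left is $|\scal{\Delta\bar g,g-\bar g}|=|\scal{\dv\bar u+\bar u_j\bar u_j,w}|$. The matrix $\bar u_j\bar u_j$ is symmetric, the symmetric part of $w$ is $-\frac12w^\top w$, and $|w|=|g-\bar g|$.
\end{proof}

Let $\tilde g$ be the solution to \eqref{eq:ambient} with $b=0$ and $\tilde g(0)=g(0)$, and set
\[
\tilde v=\dv\tilde u\;,\quad D(t)=\int_0^t\|\tilde v\|^2\;,\quad D=D(1)\;,\quad(\bar g,\bar u,\bar v)=(\tilde g,\tilde u,\tilde v)(1)\;,\quad E=E(g(0))\;.
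\]

\begin{lemma}\label{lem:step}
There exist $\eps_*,\delta_*\in(0,\frac14)$ such that the following holds for all $L\ge1$. If $\|u(0)\|_\infty\le2\eps_*$ and $\sup_t\|b(t)\|_{\CC^{-\kappa}}\le\delta\le\delta_*$, then $g$ and $\tilde g$ exist on $[0,2]$ and have these properties.
\begin{enumerate}[label=(\alph*)]
\item\label{pt:a} For $t\le2$, both $\|u(t)\|_\infty$ and $\|\tilde u(t)\|_\infty$ are at most $\|u(0)\|_\infty+\eps_*/2$, and
\[
\|u(t)\|_{\CC^{1/2}}\lesssim t^{-1/4}\;,\qquad\|u(t)-\tilde u(t)\|_\infty\lesssim\delta\;,\qquad\|\bar u\|_{\CC^k}\lesssim_k1\;.
\]
\item\label{pt:b} One has $\|\bar v\|+\|\bar v\|_\infty\lesssim\sqrt D$, and $\|u(t)-\bar u\|_\infty\lesssim\sqrt D+\delta$ for $t\in[1,2]$.
\item\label{pt:c} One has $E(\bar g)=E-D$ and $\|\bar g-g(0)\|\le\sqrt D$. For $t\le1$,
\[
|E(g(t))-E+D(t)|\le\tfrac12D(t)+C\delta^2E\;,\qquad\|g(t)-g(0)\|\le\sqrt D+C\delta\sqrt E\;.
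\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z=\sup_t(\|\nabla g\|_\infty+t^{1/4}\|\nabla g\|_{\CC^{1/2}})$. As long as $Z\le1$, \eqref{eq:products} bounds the two nonlinear terms of \eqref{eq:ambient} by $CZ^2$ in $L^\infty$ and by $C\delta Zt^{-1/4}$ in $\CC^{-\kappa}$ respectively. Their contribution to $Z$ through Duhamel's formula is $O(Z^2+\delta Z)$. The usual contraction argument gives existence, $Z\lesssim\eps_*$, and the bounds on $\|u\|_\infty$ and $\|\tilde u\|_\infty$. The difference $y=g-\tilde g$ vanishes initially and satisfies
\begin{equation}\label{eq:y}
(\partial_t-\Delta)y=O(\eps_*)\big(|y|+|\nabla y|\big)+g[b_j,u_j]\;,
\end{equation}
so $\|y\|_{\CC^1}\lesssim\delta$. By bootstrapping, all derivatives of $\tilde u$ are bounded on $[\frac12,2]$. This proves~\ref{pt:a}.

We have $\partial_t\tilde u_j=\partial_j\tilde v+[\tilde u_j,\tilde v]$, and hence
\[
\partial_t\tilde v=\Delta\tilde v+[\tilde u_j,\partial_j\tilde v]\;,\qquad\tfrac{\mrd}{\mrd t}E(\tilde g)=-\|\tilde v\|^2\;.
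\]
The first equation gives $\frac{\mrd}{\mrd t}\|\tilde v\|^2\lesssim\|\tilde v\|^2$, so that $t\|\tilde v(t)\|^2\lesssim D(t)$. By parabolic smoothing it also gives $\|\tilde v(t)\|_{\CC^1}\lesssim\sqrt D$ on $[1,2]$. Thus $\|\tilde u(t)-\bar u\|_\infty\lesssim\sqrt D$ on $[1,2]$, and \ref{pt:b} follows.

For \ref{pt:c}, the nonlinear terms of \eqref{eq:ambient} are also bounded by $C\eps_*\|\nabla g\|$ in $L^2$ and by $C\delta\|\nabla g\|_{H^{1/4}}$ in $H^{-1/4}$. Duhamel's formula yields $\|\nabla g(t)\|_{H^{1/4}}\lesssim t^{-1/8}\sqrt E$. Inserting this into \eqref{eq:y}, we find
\[
\|y(t)\|_{H^1}\lesssim t^{1/4}\delta\sqrt E\;,\qquad\|y(t)\|\lesssim t^{3/4}\delta\sqrt E\;.
\]
By Lemma~\ref{lem:energy}, $|E(g(t))-E(\tilde g(t))|\lesssim\delta^2E+\delta\sqrt{E\,D(t)}$. It remains to use $E(\tilde g(t))=E-D(t)$ and $\|\tilde g(t)-g(0)\|\le\int_0^t\|\tilde v\|\le\sqrt D$.
\end{proof}

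\subsection{Division of time into rounds}\label{subsec:rounds}

We return to the setting of Theorem~\ref{thm:gauge}. In \eqref{eq:gauge} we replace $B$ by $0$ after time $\sigma$, which does not affect the statement.

A \emph{round} starts at a stopping time $s<\sigma$ at which $N=\|\nabla g(s)\|_\infty$ is large. By the strong Markov property we may condition on the past and treat $(B(s),g(s))$ as deterministic. Here and below, ``large'' and $o(1)$ refer to the limit $N\to\infty$ for fixed $M$, uniformly over this state. Set
\[
L=N/\eps_*\;,\qquad\delta=L^{-1+2\kappa}\;,\qquad\mu_*=\mu_0\eps_*^2/16\;,\qquad m_*=\lceil12\mu_*^{-1}\log L\rceil\;.
\]
We pass to \emph{rescaled coordinates} $(t,x)\in\R_+\times\T_L$, in which $g$ stands for $g(s+t/L^2,x/L)$. This leaves the energy unchanged and gives $\|u(0)\|_\infty=\eps_*$. The rescaled map solves \eqref{eq:ambient} with $b=L^{-1}B(s+t/L^2,x/L)$, and $\|b\|_{\CC^{-\kappa}}\lesssim ML^{-1+\kappa}$ is at most $\delta$ for large $N$. Before $\sigma$, \eqref{eq:decomp} becomes
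\begin{equation}\label{eq:b}
b(t)=e^{t\Delta}b(0)+L^{-1}\big(\Psi(t)+R(t)\big)\;,
\end{equation}
where $\Psi$ now solves the heat equation on $\T_L$ driven by a white noise, again called $\xi$. By \eqref{eq:remainder} with $\gamma=1-3\kappa$, for $1\le T\le L$ we have with probability $1-o(1)$
\begin{equation}\label{eq:Rsmall}
\sup_{t\le T}\|R(t)\|_\infty\le T^{1/2}L^{-1+3\kappa}\;.
\end{equation}

The round consists of \emph{steps} $[m,m+1]$. If $\|u(m)\|_\infty\le2\eps_*$, we apply Lemma~\ref{lem:step} with initial time $m$ and denote the resulting $D,\bar u,\bar v$ by $D_m,\bar u_{m+1},\bar v_{m+1}$. Note that $D_0$ and $\bar u_1$ are deterministic.
\begin{itemize}
\item If $\|\bar u_1\|_\infty\le\eps_*/4$, we call the round \emph{idle} and end it at time $1$.
\item Otherwise it ends at the first integer $m\ge1$ such that $\|u(m)\|_\infty>2\eps_*$ or $m=m_*$.
\end{itemize}
The \emph{dissipation} $\CD$ of the round is the sum of the $D_m$ over its steps. The round is \emph{final} if $\sigma$ has occurred by its end.

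Back in the original coordinates, let $h$ be the duration of the round, $E$ the initial energy, and $N^+,E^+$ the values of $\|\nabla g\|_\infty$ and of the energy at its end. Sum Lemma~\ref{lem:step} over the steps, noting that the energy stays below $2E$ because $m_*\delta^2=o(1)$. We obtain, for all times $t$ in the round,
\begin{gather}
N^{-2}\lesssim h\lesssim N^{-2}\log N\;,\qquad\|\nabla g(t)\|_\infty\le3N\;,\qquad N^+\le N/2\ \text{ if the round is idle},\label{eq:roundN}\\
|E^+-E+\CD|\le\tfrac12\CD+CN^{4\kappa}hE\;,\qquad E(g(t))\le E+CN^{4\kappa}hE\;,\label{eq:roundE}\\
\|g(t)-g(s)\|\le\sqrt{h\CD}+CN^{2\kappa}h\sqrt E\;.\label{eq:roundL2}
\end{gather}

\section{Dissipation of energy}\label{sec:dissipation}

We now show that the noise forces $g$ to dissipate energy whenever $N$ is large, and we prove Theorem~\ref{thm:gauge}. Throughout the section, $\eta\ge0$ is a fixed smooth function of time with support in $(1,2)$ and integral one.

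\subsection{Concentrated energy}

The main result of this subsection is the following.

\begin{proposition}\label{prop:concentrated}
There exists $c_0>0$ such that, for every non-idle round with $N$ large and $E\le N^{2-2\theta}$,
\[
\P\big[\CD\ge c_0/m_*\ \text{ or the round is final}\big]\ge c_0\;.
\]
\end{proposition}

For the proof we need to know that an instability survives perturbations of small total size, however many steps they are spread over. No spectral gap is assumed.

\begin{lemma}\label{lem:cone}
For all $\Gamma\ge1$ and $\mu\in(0,1)$ there exist $\eps>0$ and $n_0$ with the following property. Let $n\ge n_0$, let $S_1,\dots,S_{n-1}$ be non-negative self-adjoint operators of norm at most $\Gamma$ on a Hilbert space, and let $w_2,\dots,w_n$ be vectors. Suppose that $\|w_2\|\le\Gamma$, that $\|S_1^pw_2\|\ge\Gamma^{-1}e^{\mu p}$ for all $p\ge0$, and that for $2\le m<n$
\[
\|S_m-S_{m-1}\|\le\eps_m\;,\qquad\|w_{m+1}-S_mw_m\|\le\eps_m(1+\|w_m\|)\;,
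\]
where $\sum_m\eps_m\le\eps$. Then $\|w_n\|\ge e^{\mu(n-n_0)/4}$.
\end{lemma}

\begin{proof}
Let $\lambda(S,w)=\scal{w,Sw}/\|w\|^2$. For $S\ge0$ the sequence $p\mapsto\scal{w,S^pw}$ is log-convex. Therefore
\[
\lambda(S,Sw)\ge\lambda(S,w)\;,\qquad\lambda(S,S^pw)\ge\big(\|S^pw\|/\|w\|\big)^{1/p}\;.
\]
Moreover $\|Sw\|\ge\lambda(S,w)\|w\|$ and $|\lambda(S,w)-\lambda(S,w')|\le4\|S\|\,\|w-w'\|/\|w\|$.

Fix $p$, depending only on $\Gamma$ and $\mu$, such that $\lambda(S_1,S_1^pw_2)\ge e^{3\mu/4}$ and $\|S_1^pw_2\|\ge2$, and set $n_0=p+3$. Write $\lambda_m=\lambda(S_m,w_m)$. If $\eps$ is small, then $w_{p+2}$ is close to $S_1^pw_2$ and $S_{p+2}$ is close to $S_1$, so that $\lambda_{p+2}\ge e^{2\mu/3}$ and $\|w_{p+2}\|\ge1$.

As long as $\lambda_m\ge e^{\mu/2}$ and $\|w_m\|\ge1$, we have $\|w_{m+1}-S_mw_m\|\le2\eps_m\|w_m\|$, and so
\[
\|w_{m+1}\|\ge(e^{\mu/2}-2\eps)\|w_m\|\ge e^{\mu/4}\|w_m\|\;,\qquad\lambda_{m+1}\ge\lambda_m-8\Gamma\eps_m-\eps_{m+1}\;.
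\]
The total decrease of $\lambda_m$ is at most $9\Gamma\eps$. For small $\eps$ both conditions therefore persist for all $m<n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:concentrated}]
We work in rescaled coordinates. Let $\CG$ be the event that the round is not final, that $\CD<c_0/m_*$, and that \eqref{eq:Rsmall} holds with $T=m_*$. It suffices to show that $\P[\CG]\le1-c$ for small $c_0$ and large $N$, with $c>0$ independent of $c_0$. We may assume that $D_0<c_0/m_*$, since otherwise $\CG$ is empty.

On $\CG$ the sum of $\sqrt{D_m}$ over the round is at most $\sqrt{c_0}$. Lemma~\ref{lem:step} gives $\|u(1)\|_\infty\le\frac32\eps_*$ and $\|u(m+1)-u(m)\|_\infty\lesssim\sqrt{D_{m-1}}+\delta$ for $m\ge1$. For small $c_0$ we thus have $\|u(m)\|_\infty\le2\eps_*$ at every integer time, so on $\CG$ the round has all $m_*$ steps.

\medskip\noindent\emph{Step 1: a shift of the noise.}
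We have $\|\bar u_1\|_\infty>\eps_*/4$ and $\|\bar v_1\|_\infty=o(1)$. By Proposition~\ref{prop:unstable} with $r=4/\eps_*$, the operator $H_{\bar u_1}$ has a normalised $\mfg$-valued eigenfunction $\phi$ with eigenvalue at most $-\mu_*$. Set
\[
\beta(t,x)=\eta(t)\nabla\phi(x)\;,\qquad\xi'=\xi+(\partial_t-\Delta)\beta\;.
\]
By Lemma~\ref{lem:modes}, the shift has norm $O(1)$ in $L^2(\R_+\times\T_L)$. The laws of $\xi$ and $\xi'$ are equivalent, so all our objects are also defined for $\xi'$, and we mark these with a prime. We claim that almost surely $\xi$ and $\xi'$ do not both belong to $\CG$. The claim implies the proposition: the Cameron--Martin formula and the Cauchy--Schwarz inequality give $\P[\xi'\in\CG]\ge c\,\P[\CG]^2$, whence $\P[\CG]+c\,\P[\CG]^2\le1$.

Suppose then that $\xi,\xi'\in\CG$, and let $w=g^{-1}g'-1$. The noises agree up to time $1$, so $w(1)=0$ and $\bar u_1'=\bar u_1$. By \eqref{eq:b}, $b'-b=L^{-1}(\beta+R'-R)$. The assumption on $E$ and \eqref{eq:Rsmall} give
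\begin{equation}\label{eq:forcing}
\big\|[R_j'-R_j,u_j']\big\|\lesssim L^{-1+4\kappa}\sqrt E\le L^{-\theta/2}\;.
\end{equation}

\medskip\noindent\emph{Step 2: a recursion for $w$.}
For $1\le m<m_*$ define, on matrix-valued functions,
\[
H_mz=-\Delta z-\bar u_{m,j}\partial_jz+\partial_jz\,\bar u'_{m,j}-\tfrac12(\bar v_mz-z\bar v_m')\;,\qquad S_m=e^{-H_m}\;,
\]
and let $\eps_m=\sqrt{D_{m-1}}+\sqrt{D'_{m-1}}+L^{-\theta/2}$. Then $\sum_m\eps_m\le3\sqrt{c_0}$ for large $N$. Since $\bar u_m$ and $\bar u_m'$ are antisymmetric, $H_m$ is self-adjoint, and $H_1=H_{\bar u_1}$. The coefficients of $H_m$ are bounded with all their derivatives, so that
\[
\|e^{-tH_m}\|_{H^a\to H^{a'}}\lesssim t^{-(a'-a)/2}\qquad\text{for }t\le1\;,\quad-\tfrac14\le a\le a'\le\tfrac54\;.
\]
By Lemma~\ref{lem:step}, $\|H_m-H_{m-1}\|_{H^1\to L^2}\lesssim\eps_{m-1}+\eps_m$, and thus
\begin{equation}\label{eq:Sdiff}
\|S_m-S_{m-1}\|\lesssim\eps_{m-1}+\eps_m\;.
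\end{equation}

Use \eqref{eq:w} with $f=[b_j,u_j]$ and $f'=[b_j',u_j']$, writing $f'-f=[b_j'-b_j,u_j']+[b_j,u_j'-u_j]$. Together with \eqref{eq:udiff}, this shows that on $[m,m+1]$
\[
(\partial_t+H_m)w=\mathcal Pw+[b_j'-b_j,u_j']\;,
\]
where $\mathcal P=\mathcal P(t)$ is the linear operator
\begin{align*}
\mathcal Pz={}&(u_j-\bar u_{m,j})\partial_jz-\partial_jz\,(u_j'-\bar u'_{m,j})-\tfrac12(\bar v_mz-z\bar v'_m)\\
&+zf'-fz+\big[b_j,(1+w)^\top(\partial_jz+[u_j,z])\big]\;.
\end{align*}
For $t\ge1$ the functions $u,u',w$ are bounded in $\CC^{1/2}$. By Lemma~\ref{lem:step}\ref{pt:b} for the first line and \eqref{eq:products} for the second, $\|\mathcal P\|_{H^{5/4}\to H^{-1/4}}\lesssim\eps_m$.

Let $F_m$ be the supremum of $\|[b_j'-b_j,u_j']\|$ over the step. Duhamel's formula gives first $\|w(m+t)\|_{H^{5/4}}\lesssim t^{-5/8}(\|w(m)\|+F_m)$ for $t\in(0,1]$, and then
\[
\Big\|w(m+1)-S_mw(m)-\int_m^{m+1}e^{-(m+1-t)H_m}[b_j'-b_j,u_j']\,\mrd t\Big\|\lesssim\eps_m\big(\|w(m)\|+F_m\big)\;.
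\]
Set $w_m=Lw(m)$, and recall \eqref{eq:forcing} and that $\beta$ is supported in the step $m=1$. We arrive at
\begin{align}
\Big\|w_2-\int_1^2\eta(t)\,e^{-(2-t)H_1}[\partial_j\phi,\bar u_{1,j}]\,\mrd t\Big\|&\lesssim\eps_1\;,\label{eq:w2}\\
\|w_{m+1}-S_mw_m\|&\lesssim\eps_m(1+\|w_m\|)\;,\qquad2\le m<m_*\;.\label{eq:wm}
\end{align}

\medskip\noindent\emph{Step 3: growth.}
By \eqref{eq:w2} and \eqref{eq:overlap}, we have $\|w_2\|\lesssim1$ and, for small $c_0$, $|\scal{w_2,\phi}|\ge\mu_*/2$. Hence $\|S_1^pw_2\|\ge\frac12\mu_*e^{\mu_*p}$ for all $p$. In view of \eqref{eq:Sdiff} and \eqref{eq:wm}, Lemma~\ref{lem:cone} applies once $c_0$ is small enough. It gives $\|w_{m_*}\|\gtrsim e^{\mu_*m_*/4}\ge L^3$. On the other hand $w$ is bounded pointwise since $G$ is compact, so $\|w_{m_*}\|\lesssim L^2$. For large $N$ this is a contradiction, which proves the claim.
\end{proof}

For $\Lambda\ge e$ let $\ell_\Lambda(N)=\log\log(N\vee\Lambda)$, and let $\one_{\mathrm{fin}}$ indicate that the round is final.

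\begin{corollary}\label{cor:drift}
There exist $c_1,c\in(0,1)$ such that, for every round with $N$ large and $E\le N^{2-2\theta}$ and for every $\Lambda\ge e$,
\begin{equation}\label{eq:drift}
\E\Big[c_1\big(\ell_\Lambda(N^+)-\ell_\Lambda(N)\big)-\tfrac14\CD-\one_{\mathrm{fin}}\Big]\le-\frac{c}{\log N}\,\one_{N\ge2\Lambda}\;.
\end{equation}
\end{corollary}

\begin{proof}
In an idle round $N^+\le N/2$, so $\ell_\Lambda$ does not increase, and it decreases by at least $\log2/\log N$ if $N\ge2\Lambda$. In any other round $N^+\le3N$, so $\ell_\Lambda$ increases by at most $\log3/\log N$, while $\E[\frac14\CD+\one_{\mathrm{fin}}]\ge c_0^2/(4m_*)\gtrsim1/\log N$. It remains to take $c_1$ small.
\end{proof}

Our Lyapunov function is
\[
X\eqdef1+E+c_1\ell_e(N)\;,
\]
with the convention that $X=0$ after a final round. If $E\le N^{2-2\theta}$, the error term in \eqref{eq:roundE} is at most $N^{-\theta}$ for large $N$. Hence \eqref{eq:drift} with $\Lambda=e$ shows that the value $X^+$ at the end of the round satisfies
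\begin{equation}\label{eq:driftI}
\E[X^+]-X\le-c/\log N\;.
\end{equation}

\subsection{Spread-out energy}

Suppose now that $E>N^{2-2\theta}$, and keep $L=N/\eps_*$. Since $E\le N^2/2$, we have $L^{2-2\theta}\lesssim E\le L^2/2$. We perform consecutive rounds $k=0,1,\dots$, each with its own rescaling, and denote by $N_k,E_k,X_k$ their initial data, by $\CD_k$ their dissipations and by $h_k$ their durations. Set
\[
T=L^{5\theta}\;,\qquad\Sigma_n=\sum_{k<n}\CD_k\;,\qquad J_n=\sum_{k<n}N_k^{\theta/4}h_k\;.
\]
Let $n\ge1$ be the first index for which one of the following holds:
\[
\text{(1) }\sum_{k<n}h_k\ge TL^{-2};\quad\text{(2) }\Sigma_n\ge L^{1/2};\quad\text{(3) round $n-1$ is final};\quad\text{(4) }J_n>L^{-2+6\theta}.
\]
We call these $n$ rounds a \emph{run}.

\begin{proposition}\label{prop:spread}
If $N$ is large and $E>N^{2-2\theta}$, then almost surely $n<\infty$ and the run has duration at most $2TL^{-2}$. Furthermore, $\E[X_n]-X_0\le-cL^{1/2}$.
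\end{proposition}

We first record some pathwise bounds. By \eqref{eq:roundN}, \eqref{eq:roundE} and induction on $k$, for $k<n$ we have $E/2\le E_k\le2E$. Hence $N_k\gtrsim L^{1-\theta}$, so that round $k$ is well defined and $h_k\le N_k^{\theta/4}h_k\le L^{-2+3\theta}$. Consequently the run lasts at most $2TL^{-2}$, and for all $k\le n$
\begin{equation}\label{eq:runE}
J_k\le2L^{-2+6\theta}\;,\qquad|E_k-E+\Sigma_k|\le\tfrac12\Sigma_k+CL^{6\theta}\;.
\end{equation}
Likewise $E(g(t))\le E+CL^{6\theta}$ throughout the run. The core of the proof is the next lemma.

\begin{lemma}\label{lem:many}
Let $\CG$ be the event that $n<\infty$ and none of (2), (3), (4) holds at $n$. Then $\P[\CG]\le\frac{23}{24}+o(1)$.
\end{lemma}

\begin{proof}
We use the rescaled coordinates of round $0$ for the whole run. On $\CG$ the run covers the interval $[0,T]$, and \eqref{eq:b} holds there. Let $\bar g,\bar u,\bar v,D$ be the deterministic quantities of Lemma~\ref{lem:step} for the very first step. We may assume that $D<L^{1/2}$, so that
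\[
\|\bar u\|_\infty\le1\;,\qquad\|\bar u\|^2=2(E-D)\gtrsim L^{2-2\theta}\;,\qquad\|\bar v\|^2\lesssim L^{1/2}\;.
\]

\medskip\noindent\emph{Step 1: counting unstable modes.}
Let $r=L^{2\theta}$. The set $\{|\bar u|\ge1/r\}$ has measure at least $cL^{2-2\theta}$, so it contains at least $cL^{2-6\theta}$ points at mutual distances at least $3R_0r$. Let $x$ be one of them. If $|\bar v|>\eps_0r^{-2}$ somewhere in $U(x,R_0r)$ then, since $\|\nabla\bar v\|_\infty\lesssim1$, the integral of $|\bar v|^2$ over $U(x,R_0r+1)$ is at least $cr^{-8}$. This can happen for only $O(L^{1/2+16\theta})$ of the points.

At all other points Proposition~\ref{prop:unstable} applies and gives test functions with disjoint supports. By the min-max principle, $H=H_{\bar u}$ has orthonormal $\mfg$-valued eigenfunctions $\phi_1,\dots,\phi_d$ with eigenvalues $-\mu_i$, where
\[
d\gtrsim L^{2-6\theta}\;,\qquad\mu_i\ge\mu\eqdef\mu_0L^{-4\theta}\;.
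\]
By Lemma~\ref{lem:modes} and Sobolev embedding, $\mu_i\lesssim1$ and $\sup_x\sum_i|\nabla^k\phi_i(x)|^2\lesssim_k1$.

\medskip\noindent\emph{Step 2: a random test function.}
For $t\ge1$ write $\Psi(t)=e^{(t-1)\Delta}\Psi(1)+\hat\Psi(t)$ and define
\[
Y_i=\int_1^Te^{-\mu_i(t-1)}\scal{[\hat\Psi_j(t),\bar u_j],\phi_i}\,\mrd t\;,\qquad\Phi(t)=\sum_{i\le d}Y_ie^{-\mu_i(t-1)}\phi_i\;.
\]
The vector $Y$ is centred Gaussian and independent of the noise before time $1$. Moreover
\begin{equation}\label{eq:Phi}
\partial_t\Phi=H\Phi\;,\qquad\int_1^T\scal{[\hat\Psi_j,\bar u_j],\Phi}\,\mrd t=|Y|^2\;.
\end{equation}
Shifting the noise by $(\partial_t-\Delta)(\eta\nabla\phi_i)$, which has $L^2$ norm $O(1)$, changes $Y_i$ by at least $c\mu$ in absolute value, by \eqref{eq:overlap}. Hence $\E Y_i^2\gtrsim\mu^2$ and $\E|Y|^2\gtrsim L^{2-14\theta}$. Since $\E|Y|^4\le3(\E|Y|^2)^2$, the Paley--Zygmund inequality gives
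\begin{equation}\label{eq:PZ}
\P\big[|Y|^2\ge cL^{2-14\theta}\big]\ge\tfrac1{12}\;.
\end{equation}
For a unit vector $z\in\R^d$, we have $z\cdot Y=\int_1^T\scal{\hat\Psi,F}\,\mrd t$ for some deterministic $F$ with $\|F(t)\|\lesssim1$. The covariance matrix of $Y$ therefore has norm $O(T^3)$. By Step 1, each space-time derivative of $\Phi$ of order at most two has variance $O(T^3)=O(L^{15\theta})$ at every point. Gaussian moment bounds and Sobolev embedding with a large exponent show that, with probability $1-o(1)$,
\begin{equation}\label{eq:Phibound}
\sup_{1\le t\le T}\|\Phi(t)\|_{\CC^1}\le L^{8\theta}\;.
\end{equation}

\medskip\noindent\emph{Step 3: linearisation.}
Suppose that $\CG$, \eqref{eq:Rsmall} and \eqref{eq:Phibound} hold, and let $w=\bar g^{-1}g-1$. Summing \eqref{eq:roundL2} over the run and rescaling, we get for $t\le T$
\[
\|w(t)\|\lesssim\sqrt D+\sqrt{T\Sigma_n}+LJ_n\sqrt E\lesssim L^{1/4+3\theta}\;.
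\]
Also $E(g(t))-E(\bar g)\le D+CL^{6\theta}\lesssim L^{1/2}$. Lemma~\ref{lem:energy} and \eqref{eq:udiff} thus give
\begin{equation}\label{eq:H1}
\|w(t)\|_{H^1}+\|u(t)-\bar u\|\lesssim L^{1/4+3\theta}\;.
\end{equation}
Apply \eqref{eq:w} to the pair $(\bar g,g)$, with $f=-\bar v$ and $f'=[b_j,u_j]$. This yields
\[
(\partial_t+H)w=\bar v+[b_j,\bar u_j]+q_1+q_2\;,
\]
where
\[
q_1=-\partial_jw\,(u_j-\bar u_j)+\tfrac12(\bar vw+w\bar v)\;,\qquad q_2=(1+w)[b_j,u_j]-[b_j,\bar u_j]\;.
\]
We test this equation against $\Phi$ over $[1,T]$ and insert \eqref{eq:b} and \eqref{eq:Phi}. The result is
\begin{equation}\label{eq:tested}
L^{-1}|Y|^2+V\cdot Y=\scal{w(T),\Phi(T)}-\int_1^T\scal{L^{-1}[R_j,\bar u_j]+q_1+q_2,\Phi}\,\mrd t\;.
\end{equation}
Here $V\cdot Y$ collects the pairings of $\Phi$ with $w(1)$, with $\bar v$, and with the terms coming from $b(0)$ and $\Psi(1)$. In particular $V\in\R^d$ depends only on the noise before time $1$.

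\medskip\noindent\emph{Step 4: the error terms.}
Since $\mu T=\mu_0L^\theta$, we have $|\scal{w(T),\Phi(T)}|\le L^3e^{-\mu(T-1)}\le1$. By \eqref{eq:Rsmall} and \eqref{eq:Phibound}, the term containing $R$ is $O(L^{16\theta})$. By \eqref{eq:H1}, $\|q_1\|_{L^1}\lesssim L^{1/2+6\theta}$, so that $q_1$ contributes $O(L^{1/2+19\theta})$.

For $q_2$, write $\scal{q_2,\Phi}=\scal{b_j,Z_j}$ with
\[
Z_j=[u_j-\bar u_j,(1+w)^\top\Phi]+[\bar u_j,w^\top\Phi]\;,\qquad\|Z\|\lesssim L^{1/4+11\theta}\;.
\]
Consider a time in round $k$ at which a fraction $\varsigma\in(0,1]$ of the current step has elapsed. Lemma~\ref{lem:step}\ref{pt:a} gives $\|u\|_\infty\lesssim N_k$ and $\|u\|_{\CC^{1/2}}\lesssim N_k^{3/2}\varsigma^{-1/4}$ in the original coordinates, and a fortiori in the present ones. As $N_k\gtrsim L^{1-\theta}$, it follows that $\|Z\|_{H^{1/4}}\lesssim L\|Z\|_{\CC^{1/2}}\lesssim N_k^4\varsigma^{-1/4}$. Since $\|b\|_{H^{-2\kappa}}\lesssim L\delta=L^{2\kappa}$, interpolation gives
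\[
|\scal{b_j,Z_j}|\lesssim L^{2\kappa}\|Z\|^{1-8\kappa}\|Z\|_{H^{1/4}}^{8\kappa}\lesssim L^{1/4+11\theta}N_k^{\theta/4}\varsigma^{-2\kappa}\;.
\]
The time integral of this is at most $CL^{1/4+11\theta}L^2J_n\lesssim L^{1/4+17\theta}$. Altogether, the right-hand side of \eqref{eq:tested} is $O(L^{1/2+19\theta})$.

On the other hand, $Y$ is symmetric and independent of $V$. By \eqref{eq:PZ}, with probability at least $\frac1{24}$ we have both $|Y|^2\ge cL^{2-14\theta}$ and $V\cdot Y\ge0$. The left-hand side of \eqref{eq:tested} is then at least $cL^{1-14\theta}$. For large $N$ this event is therefore incompatible with the assumptions of Step 3, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:spread}]
Let $\Lambda=L^2$. Then \eqref{eq:drift} holds for every round of the run. Indeed, if $N_k\ge\Lambda/3$ then $E_k\le L^2\le N_k^{2-2\theta}$ and Corollary~\ref{cor:drift} applies, while if $N_k<\Lambda/3$ then $\ell_\Lambda$ does not change. Summing over the rounds, we obtain for every integer $p$
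\begin{equation}\label{eq:summed}
c_1\E\,\ell_\Lambda(N_{n\wedge p})+c\,\E\sum_{k<n\wedge p}\frac{\one_{N_k\ge2\Lambda}}{\log N_k}\le c_1\ell_\Lambda(N)+\tfrac14\E\,\Sigma_{n\wedge p}+1\;.
\end{equation}
By \eqref{eq:runE} the right-hand side is $O(L^2)$. If $n=\infty$, then $\sum_kh_k<\infty$ forces $N_k\to\infty$, and $N_k\le3^kN$ makes the sum on the left diverge as $p\to\infty$. Hence $n<\infty$ almost surely, and \eqref{eq:summed} also holds for $p=\infty$ by Fatou's lemma.

For $N_k\ge2\Lambda$ we have $N_k^{\theta/4}h_k\lesssim\Lambda^{-2+\theta/2}/\log N_k$. Treating these rounds with \eqref{eq:summed}, we get
\[
\E J_n\lesssim\Lambda^{\theta/4}TL^{-2}+\Lambda^{-2+\theta/2}L^2\lesssim L^{-2+11\theta/2}\;.
\]
So (4) has probability $o(1)$. By Lemma~\ref{lem:many}, (2) or (3) holds with probability at least $\frac1{25}$.

Finally, $X_n\le1+E_n-E_n\one_{(3)}+c_1\ell_\Lambda(N_n)$. Combining \eqref{eq:runE} with \eqref{eq:summed}, we find
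\[
\E[X_n]-X_0\le-\E\big[\tfrac14\Sigma_n+E_n\one_{(3)}\big]+CL^{6\theta}\;.
\]
If (2) fails then $E_n\ge E/2\ge L^{1/2}$. The expectation on the right is therefore at least $L^{1/2}/100$, which completes the proof.
\end{proof}

\subsection{Non-explosion of the gauge equation}

\begin{proof}[Proof of Theorem~\ref{thm:gauge}]
Let $K$ be large and start from a state with $N>K$. We proceed in \emph{stages}. A stage is a single round if $E\le N^{2-2\theta}$, and a run otherwise. We stop at the end $\hat\tau$ of the first stage which contains a final round or after which $N\le K$.

By \eqref{eq:driftI} and Proposition~\ref{prop:spread}, the values of $X$ at the ends of the stages form a non-negative supermartingale. Its conditional decrement is at least $c/\log N$ for a single round and at least $1$ for a run. The sum of these decrements has finite expectation, so there are almost surely only finitely many runs. After the last run, $N$ at most triples in each stage, so infinitely many further stages would make $\sum1/\log N$ diverge. The procedure therefore stops after finitely many rounds, and $\|\nabla g\|_\infty$ is bounded on $[0,\hat\tau]$.

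From a state with $N\le K$, Lemma~\ref{lem:step} with $L=K/\eps_*$ continues the solution for a time $\eps_*^2/K^2$. Alternating this with the above procedure proves~\ref{pt:nonexp}.

For \ref{pt:down}, let $W(x)=-(x+K)^{-\theta/2}$. By concavity, the conditional decrement of $W(X)$ in a stage is at least $W'(X)$ times that of $X$. For a single round, $X+K\lesssim N^{2-2\theta}$, so this is at least $cN^{-2+\theta}/\log N$. For a run, $X+K\lesssim L^2$, so it is at least $cL^{-3/2-\theta}$. In both cases it exceeds a constant times the largest possible duration of the stage, which is $CN^{-2}\log N$ and $2L^{-2+5\theta}$ respectively. Since $-K^{-\theta/2}\le W\le0$, we conclude that $\E[\tau_K\wedge\sigma]\le\E\hat\tau\lesssim K^{-\theta/2}$.
\end{proof}

\section{Global existence and the invariant measure}\label{sec:global}

In this section we return to the SYM equation and prove the main results.

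\subsection{Global existence}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
The equation depends on $G$ only through $\mfg$. It splits into an equation on the semisimple part of $\mfg$ and a stochastic heat equation on the centre, where the renormalisation vanishes \cite[Rems.~2.8, 2.10]{CCHS22}. The latter is global, so we may assume that $G$ is a semisimple adjoint group. By \ref{K:local} and the Markov property we may also assume that $\alpha\ge1-\kappa$.

Let $\rho(a)<M$. Since smooth gauge transformations are dense, $a=B(0)^{g(0)}$ with $g(0)$ smooth and $|B(0)|_\alpha<M$. By Theorem~\ref{thm:gauge}\ref{pt:nonexp}, applied with larger and larger bounds on $B$, the solution $g$ to \eqref{eq:gauge} does not blow up before $B$ does. By \ref{K:cov}, $A$ lives at least as long as $B$. Hence \eqref{eq:remainder} gives
\[
\omega_M(t)\eqdef\sup_{\rho(a)<M}\P[T^*\le t]\longrightarrow0\qquad\text{as }t\downarrow0\;.
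\]

Now fix any initial condition. Let $s_k$ be the first time, after $|A|_\alpha$ has reached $k$, at which $\rho(A)\le M-1$. By the strong Markov property, $\P[s_k<T^*\le s_k+t]\le\omega_M(t)$. On the event
\[
\Big\{T^*<\infty\,,\ \liminf_{s\uparrow T^*}\rho(A(s))<M-1\Big\}
\]
we have $s_k<T^*$ for all $k$ and $s_k\to T^*$. By Fatou's lemma this event has probability at most $\omega_M(t)$ for every $t>0$, so it is a null set. As $M$ is arbitrary, $\rho(A(s))\to\infty$ as $s\uparrow T^*$ almost surely on $\{T^*<\infty\}$. By \ref{K:orbit}, the projection of $A$ is the Markov process on orbits, and $T^*=\infty$.
\end{proof}

\subsection{Uniformity along orbits}

\begin{lemma}\label{lem:balls}
Let $t,M>0$. Uniformly over $|a|_\alpha\le M$, the random variables $\sup_{s\le t}|A(s)|_\alpha$ are bounded in probability and the laws of $A(t)$ are tight.
\end{lemma}

\begin{proof}
Let $\eps>0$, and use \eqref{eq:decomp} and \eqref{eq:remainder} with some $\gamma>\alpha/2$. There exist $t_0\in(0,t)$ and a compact set $\CK\subset\Omega^1_\alpha$ such that, with probability at least $1-\eps$, the solution stays in a fixed ball up to time $t_0$ and $A(t_0)\in\CK$. Indeed, $e^{t_0\Delta}a+R(t_0)$ is bounded in $\CC^\gamma$, which embeds compactly into $\Omega^1_\alpha$, and $\Psi$ does not depend on $a$. By Theorem~\ref{thm:global} and continuity in the initial condition, the laws on $\CC([0,t],\Omega^1_\alpha)$ of the solutions started in $\CK$ form a compact, and hence tight, family. We conclude by the Markov property.
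\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
Passing to the adjoint group can only decrease $\rho$, so we may assume that $G$ is adjoint. Let $\rho(a)\le M$, write $a=B(0)^{g(0)}$ with $g(0)$ smooth and $|B(0)|_\alpha<M+1$, and use the coupling \ref{K:cov}. Fix $\eps>0$. None of the constants chosen below depends on $a$.

By Lemma~\ref{lem:balls} there is $M_1>M+1$ such that $|B|_\alpha<M_1$ on $[0,t]$ with probability at least $1-\eps$. By Theorem~\ref{thm:gauge}\ref{pt:down} with this $M_1$, there is $K$ such that $\P[\tau_K\wedge\sigma\ge t/2]\le\eps$. As the gauge action is bounded on bounded sets, there is then $M_2$ such that $A=B^g$ visits the ball of radius $M_2$ before time $t/2$ with probability at least $1-2\eps$. By the strong Markov property of $A$ and Lemma~\ref{lem:balls}, there is $M_3$ such that $|A(t/2)|_\alpha\le M_3$ with probability at least $1-3\eps$. A last application of Lemma~\ref{lem:balls} gives a compact set which contains $A(t)$ with probability at least $1-4\eps$.
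\end{proof}

\subsection{The invariant measure}

The following irreducibility property is an instance of the support theorem of \cite{HS22}. We include a direct argument in the topology that we need.

\begin{lemma}\label{lem:irreducible}
One has $P_t(a,O)>0$ for all $t>0$, all $a\in\Omega^1_\alpha$ and all non-empty open sets $O\subset\Omega^1_\alpha$.
\end{lemma}

\begin{proof}
With positive probability the solution stays in some compact set $\CK$ during $[0,t]$. By the Markov property it thus suffices to prove the claim for all $a\in\CK$ and all sufficiently small $t$.

Choose a smooth $a_*$ and $\eps>0$ such that $O$ contains the ball of radius $3\eps$ around $a_*$. Choose finitely many smooth forms such that every $a\in\CK$ is within distance $\eps$ of one of them, say $a_1$. Let $\chi$ be smooth, vanishing near $0$, with $\chi(1)=1$, and set $\beta(s)=\chi(s/t)e^{s\Delta}(a_*-a_1)$.

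Shifting the noise by $(\partial_s-\Delta)\beta$ on $[0,t]$ amounts to replacing $e^{s\Delta}a$ by $e^{s\Delta}a+\beta(s)$ in the fixed point problem behind \ref{K:local}. Uniformly in $t$, the spatial derivatives of $\beta$ are bounded and $|\partial_s\beta|\lesssim1/s$ on $[0,t]$. These are the bounds satisfied by the heat flow of a bounded initial condition, or better, so the existence time and the bound on $R$ in \ref{K:local} remain uniform. The shifted solution at time $t$ is
\[
e^{t\Delta}(a-a_1)+e^{t\Delta}a_*+\Psi(t)+R(t)\;.
\]
For small $t$ it lies in $O$ with probability at least $\frac12$. The claim follows from the Cameron--Martin theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ergodic}]
If $\mfg$ has a non-trivial centre, then the spatial mean of the central component of $A$ is a Brownian motion, and there is no invariant probability measure.

Suppose that $\mfg$ is semisimple. By Theorem~\ref{thm:global} and \ref{K:orbit}, the projection of any solution is the Markov process on $\mfO_\alpha$. Start SYM from the image of $\mu_\YM$ under a measurable selection $\mfO_\alpha\to\Omega^1_\alpha$, which exists by \cite[Sec.~7.4]{CCHS22}. Then the law of $\rho(A(t))$ does not depend on $t$. By Theorem~\ref{thm:tight} and the Markov property, the laws of $A(t+1)$, $t\ge0$, are tight. The Krylov--Bogoliubov argument yields an invariant probability measure $\nu$, whose image in $\mfO_\alpha$ is $\mu_\YM$.

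By \ref{K:feller}, Lemma~\ref{lem:irreducible} and Doob's theorem \cite{DPZ96,KS15}, $\nu$ is unique and
\[
f_t(a)\eqdef\|P_t(a,\cdot)-\nu\|_{\mathrm{TV}}
\]
decreases to $0$ for every $a$. The functions $P_1f_t$ are continuous by \ref{K:feller}, so by Dini's theorem they converge to $0$ uniformly on compact sets. Since $f_{t+2}\le P_1(P_1f_t)$, Theorem~\ref{thm:tight} shows that $f_t\to0$ uniformly on $\{\rho\le M\}$.
\end{proof}

\begin{thebibliography}{JGNKJ17}

\bibitem[BC23]{BC23}
B.~Bringmann and S.~Cao.
A para-controlled approach to the stochastic Yang--Mills equation in two dimensions.
arXiv:2305.07197 (2023).

\bibitem[BCHZ26]{BCHZ26}
B.~Bringmann, S.~Cao, M.~Hairer, and W.~Zhao.
Construction of the 2D non-Abelian Yang--Mills--Higgs measure via stochastic quantisation.
arXiv:2611.03640 (2026).

\bibitem[BRS87]{BRS87}
F.~Burstall, J.~Rawnsley, and S.~Salamon.
Stable harmonic 2-spheres in symmetric spaces.
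\emph{Bull. Amer. Math. Soc.} \textbf{16} (1987), 274--278.

\bibitem[BT73]{BT73}
C.~Bardos and L.~Tartar.
Sur l'unicit\'e r\'etrograde des \'equations paraboliques et quelques questions voisines.
\emph{Arch. Ration. Mech. Anal.} \textbf{50} (1973), 10--25.

\bibitem[CCHS22]{CCHS22}
A.~Chandra, I.~Chevyrev, M.~Hairer, and H.~Shen.
Langevin dynamic for the 2D Yang--Mills measure.
\emph{Publ. Math. IH\'ES} \textbf{136} (2022), 1--147. arXiv:2006.04987.

\bibitem[CDY92]{CDY92}
K.-C.~Chang, W.-Y.~Ding, and R.~Ye.
Finite-time blow-up of the heat flow of harmonic maps from surfaces.
\emph{J. Differential Geom.} \textbf{36} (1992), 507--515.

\bibitem[CLMS93]{CLMS93}
R.~Coifman, P.-L.~Lions, Y.~Meyer, and S.~Semmes.
Compensated compactness and Hardy spaces.
\emph{J. Math. Pures Appl.} \textbf{72} (1993), 247--286.

\bibitem[CS26]{CS26}
I.~Chevyrev and H.~Shen.
Invariant measure and universality of the 2D Yang--Mills Langevin dynamic.
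\emph{Comm. Pure Appl. Math.} \textbf{79} (2026), 1973--2102. arXiv:2302.12160.

\bibitem[DeT83]{DeT83}
D.~M.~DeTurck.
Deforming metrics in the direction of their Ricci tensors.
\emph{J. Differential Geom.} \textbf{18} (1983), 157--162.

\bibitem[DPZ96]{DPZ96}
G.~Da~Prato and J.~Zabczyk.
\emph{Ergodicity for infinite dimensional systems}.
Cambridge University Press, 1996.

\bibitem[DZ89]{DZ89}
G.~Dell'Antonio and D.~Zwanziger.
Ellipsoidal bound on the Gribov horizon contradicts the perturbative renormalization group.
\emph{Nuclear Phys. B} \textbf{326} (1989), 333--350.

\bibitem[HM18]{HM18}
M.~Hairer and J.~Mattingly.
The strong Feller property for singular stochastic PDEs.
\emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{54} (2018), 1314--1340.

\bibitem[Hoc19]{Hoc19}
A.~Hocquet.
Finite-time singularity of the stochastic harmonic map flow.
\emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{55} (2019). arXiv:1606.02939.

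\bibitem[HS22]{HS22}
M.~Hairer and P.~Sch\"onbauer.
The support of singular stochastic partial differential equations.
\emph{Forum Math. Pi} \textbf{10} (2022), e1.

\bibitem[JGNKJ17]{JGNKJ17}
C.~Jin, R.~Ge, P.~Netrapalli, S.~M.~Kakade, and M.~I.~Jordan.
How to escape saddle points efficiently.
\emph{Proc. Mach. Learn. Res.} \textbf{70} (2017), 1724--1732.

\bibitem[KS15]{KS15}
A.~Kulik and M.~Scheutzow.
A coupling approach to Doob's theorem.
\emph{Rend. Lincei Mat. Appl.} \textbf{26} (2015), 83--92.

\bibitem[Ne\v c66]{Nec66}
J.~Ne\v cas.
Sur les normes \'equivalentes dans $W^{(k)}_p(\Omega)$ et sur la coercivit\'e des formes formellement positives.
In \emph{\'Equations aux d\'eriv\'ees partielles}, Presses de l'Universit\'e de Montr\'eal, 1966.

\bibitem[Uhl89]{Uhl89}
K.~Uhlenbeck.
Harmonic maps into Lie groups (classical solutions of the chiral model).
\emph{J. Differential Geom.} \textbf{30} (1989), 1--50.

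\bibitem[Zwa81]{Zwa81}
D.~Zwanziger.
Covariant quantization of gauge fields without Gribov ambiguity.
\emph{Nuclear Phys. B} \textbf{192} (1981), 259--269.

\end{thebibliography}

\end{document}
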